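\documentclass[onecolumn]{IEEEtran}
\usepackage{times,amssymb,amsmath,amsfonts,amsthm}
\usepackage[noadjust]{cite}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\ml}{\mathcal}
\newcommand{\F}{\mathbb{F}}

\begin{document}
\title{Steiner systems and optimal constant weight codes of polynomial length}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Wilson's theorem says that a Steiner system $S(2,k,n)$ exists whenever $n$ satisfies the obvious divisibility conditions and is large enough in terms of $k$. How large $n$ has to be has been open since the 1970s. The known obstructions are quadratic in $k$, while the known sufficient bounds are at least exponential.

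We show that a polynomial bound suffices. There is an absolute constant $n_0$ such that, for $n\geq\max\{n_0,k^{200}\}$, the divisibility conditions guarantee a $2$-$(n,k,\lambda)$ design for every $\lambda$. In the same range we determine the exact maximum size of a binary code of length $n$, constant weight $k$ and minimum distance $2k-2$. We also show that every partial Steiner system embeds in a Steiner system whose order is polynomial in both the original order and the block size. The construction places copies of a small structure on the cosets of a spread, and chooses the copies so that all remaining pairs can be absorbed.

\medskip
\noindent {{\it Keywords and phrases\/}: Steiner system, Wilson's theorem, constant weight code, Johnson bound, spread, transversal design.}
\end{abstract}

\section{Introduction}\label{secintro}

Many problems in coding theory ask for a large family of $k$-subsets of an $n$-set in which no pair of elements is covered twice. The characteristic vectors of such a family form a binary code of length $n$, constant weight $k$ and minimum distance at least $2k-2$. The largest size $A(n,2k-2,k)$ of such a code satisfies the Johnson bound \cite{Johnson}
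\begin{equation}\label{johnson}
A(n,2k-2,k)\leq J(n,k):=\Big\lfloor\frac{n}{k}\Big\lfloor\frac{n-1}{k-1}\Big\rfloor\Big\rfloor .
\end{equation}

A family that covers every pair exactly once is a Steiner system $S(2,k,n)$. More generally, a family that covers every pair exactly $\lambda$ times, with repeated blocks allowed, is a $2$-$(n,k,\lambda)$ design. Such a design can exist only if
\begin{equation}\label{admissible}
\lambda(n-1)\equiv0\pmod{k-1}\qquad\text{and}\qquad \lambda n(n-1)\equiv0\pmod{k(k-1)}.
\end{equation}
Wilson \cite{Wilson} proved that these conditions are sufficient when $n$ is large enough. Caro and Yuster \cite{CY} later determined $A(n,2k-2,k)$ for every fixed $k$ and all sufficiently large $n$.

Let $v(k)$ be the least integer such that an $S(2,k,n)$ exists for every $n\geq v(k)$ satisfying (\ref{admissible}) with $\lambda=1$. The Bruck--Ryser theorem \cite{BR} gives $v(k)>k^2-k+1$ for infinitely many $k$. The upper bounds are far larger. Chang \cite{Chang} made Wilson's argument explicit and obtained the threshold $\exp(\exp(k^{k^2}))$. The existence theorems for designs of arbitrary strength \cite{Keevash14,GKLO,DP} gave new proofs of Wilson's theorem, and the short proof of Keevash \cite{Keevash24} yields a threshold of the form $\exp(k^{O(1)})$. We know of no earlier subexponential bound. In fact, for general $k$ we know of no earlier construction of even one $S(2,k,n)$ with $k<n\leq k^{O(1)}$.

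Approximate solutions are available much sooner. Kuzjurin \cite{Kuzjurin} showed that the bound (\ref{johnson}) is attained up to a factor $1-o(1)$ when $k=o(\sqrt n)$. The difficulty is therefore to cover the last pairs exactly.

Our starting point is a construction of Ma and Ge \cite{MaGe}, who obtained binary locally repairable codes that meet a Johnson-type bound. They take a partial spread and put a copy of one weakly independent set in each of its members. The spread prevents all conflicts between different copies, so each copy may be written in an arbitrary basis. In design theory the same principle underlies Wilson's fundamental construction \cite{Wilson}. The choice of bases plays no role in \cite{MaGe}, but for us it is the main tool. We put a copy of a group divisible design on each coset of a spread of $\F_q^2$, and we label the copies so that they contain many prescribed blocks. Exchanging these blocks for others then covers the pairs that an approximate solution has missed.

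In this paper we prove that $v(k)$ is bounded by a polynomial in $k$. More precisely, there is an absolute constant $n_0$ such that the conditions (\ref{admissible}) are sufficient for all $k\geq3$, all $\lambda\geq1$ and all $n\geq\max\{n_0,k^{200}\}$ (Theorem \ref{thmdesign}). For the same $n$ and $k$, and with no divisibility assumption, we determine $A(n,2k-2,k)$ exactly (Theorem \ref{thmcode}). We also obtain embeddings of partial Steiner systems of polynomial order (Corollary \ref{corembed}).

Section \ref{secpre} collects notation and the published results that we use. In Section \ref{secabs} we build from a spread a graph that absorbs sparse divisible multigraphs. Section \ref{secopt} uses this graph to construct designs and optimal codes. Section \ref{secend} discusses the exponent and some remaining questions.

\section{Preliminaries}\label{secpre}

We use the following notation and conventions.
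\begin{itemize}
\item $[s]=\{1,\ldots,s\}$, and $\F_q$ is the field with $q$ elements.
\item A multigraph has no loops and is identified with a formal sum of unordered pairs. We write $e(G)$ for its number of edges and $\Delta(G)$ for its maximum degree, both counted with multiplicity.
\item $K_s$ is the complete graph on $s$ vertices, and $K_{a\times s}$ is the complete multipartite graph with $a$ parts of size $s$.
\item A \emph{block} is a set of $k$ vertices. For a multiset $\ml B$ of blocks, $\partial\ml B$ is the sum of the complete graphs on its members.
\item We always assume that $n\geq n_0$ and $3\leq k\leq n^{1/200}$, where $n_0$ is a sufficiently large absolute constant. We put $M=\lceil n^{1/13}\rceil$ and $g=2(k-1)$. Then
\begin{equation}\label{standing}
k^{15}\leq M\qquad\text{and}\qquad M^{13}/2\leq n\leq M^{13}.
\end{equation}
All numerical estimates below follow from (\ref{standing}) once $M$ exceeds an absolute constant.
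\end{itemize}

\begin{definition}
A multiset $\ml B$ of blocks is a packing of a multigraph $G$ if $G-\partial\ml B$ has no negative coefficient, and then $G-\partial\ml B$ is its leave. A packing with empty leave is a decomposition. We call $G$ divisible if $k-1$ divides every degree of $G$ and $\binom k2$ divides $e(G)$.
\end{definition}

Thus a $2$-$(n,k,\lambda)$ design is a decomposition of $\lambda K_n$, and (\ref{admissible}) says that $\lambda K_n$ is divisible. The leave of a packing of a divisible multigraph is again divisible.

A decomposition of $K_{k\times s}$ is a transversal design, and is equivalent to $k-2$ mutually orthogonal Latin squares of order $s$. We need two results that rest on sieve methods.

\begin{lemma}\cite{Beth}\label{lembeth}
For every sufficiently large $s$ there are at least $s^{1/14.8}$ mutually orthogonal Latin squares of order $s$. In particular, $K_{k\times s}$ has a decomposition for every $s\geq M$.
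\end{lemma}

\begin{lemma}\cite{BHP}\label{lemprime}
For every sufficiently large $x$, the interval $[x-x^{0.525},x]$ contains a prime.
\end{lemma}

The remaining tools are standard.

\begin{lemma}\cite{SS}\label{lemss}
If $G_1$ and $G_2$ are simple graphs on the same $s$ vertices and $2\Delta(G_1)\Delta(G_2)<s$, then some permutation of the vertices maps $G_1$ to a graph edge-disjoint from $G_2$.
\end{lemma}

\begin{lemma}\cite{HS}\label{lemhs}
The vertex set of a simple graph with $at$ vertices and maximum degree less than $t$ can be partitioned into $t$ independent sets of size $a$.
\end{lemma}

\begin{lemma}\cite[Lemma 5.1.1]{AS}\label{lemlll}
Consider finitely many independent random variables and finitely many events, each depending on at least one and at most ten of the variables. Suppose that, for every variable, the probabilities of the events depending on it sum to at most $1/40$. Then with positive probability none of the events occurs.
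\end{lemma}

This is the Lov\'asz local lemma with $x_E=2\Pr(E)$. Indeed, the numbers $x_{E'}$ of the events $E'$ sharing a variable with $E$ sum to at most $1/2$, so the product of the numbers $1-x_{E'}$ is at least $1/2$.

\section{An absorbing graph from a spread}\label{secabs}

In this section we construct a complete multipartite graph $\Gamma$ on almost $n$ vertices. We then show that $\Gamma+L$ has a decomposition for a wide class of sparse divisible multigraphs $L$.

\subsection{The outer and inner structures}

We first choose the parameters.

\begin{lemma}\label{lempar}
There are an integer $u=(k-1)k^{j}$, a prime $q$, a multiple $m$ of $g$, and integers $w_s=k^{i_s}m$ with $i_s\geq0$ for $s\in\F_q$, such that
\begin{itemize}
\item[(1)] $u\geq M^6/(2k)$ and $u\leq q\leq u+u^{3/5}$;
\item[(2)] $M\leq m\leq 2k^2M$;
\item[(3)] $w_s\leq4k^2u$ for every $s$, and $uq/2\leq\sum_s w_s\leq2kuq$;
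\item[(4)] the number $h=n-muq-\sum_sw_s$ satisfies $0\leq h<km$.
\end{itemize}
\end{lemma}

\begin{proof}
Take the largest $j$ for which $u=(k-1)k^j$ satisfies $2Mu^2\leq n$. Then $n<2k^2Mu^2$, so $u\geq M^6/(2k)$. Lemma \ref{lemprime} with $x=u+u^{3/5}$ provides $q$. Let $m$ be the largest multiple of $g$ with $(m+1)uq\leq n$. Since $3M/2\leq n/(uq)<2k^2M$, we obtain (2). We also have $uq\leq n-muq<2kuq$.

Let $T$ be the largest integer with $T\equiv q\pmod{k-1}$ and $m(uq+T)\leq n$. Then $0\leq n-m(uq+T)<km$. Hence $uq/2\leq mT\leq2kuq$, and in particular $T>q$.

Let $I$ be the least integer with $k^Im\geq4ku$, so that $k^Im\leq 4k^2u$ and $T/k^I\leq q/2$. Divide $T$ by $k^I$ and expand the remainder in base $k$. This writes $T$ as a sum of at most $q/2+(k-1)I\leq q$ powers of $k$, none larger than $k^I$. The number of terms is congruent to $T$, and hence to $q$, modulo $k-1$. Replacing a term $k^i>1$ by $k$ terms $k^{i-1}$ adds $k-1$ terms, and this can be repeated until there are $T>q$ terms. At some stage there are exactly $q$ terms, and we take these as the numbers $k^{i_s}$.
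\end{proof}

\begin{construction}\label{conhost}
Consider the spread of $\F_q^2$ by its one-dimensional subspaces, and fix $C\subseteq\F_q$ with $|C|=u$. The finite points are the elements of $C\times\F_q$. We add one infinite point $\infty_s$ for each $s\in\F_q$. The cosets of the non-vertical members of the spread give the $q^2$ lines
$$\{(x,sx+b)\mid x\in C\}\cup\{\infty_s\},\qquad s,b\in\F_q.$$
The groups are the sets $\{x\}\times\F_q$ for $x\in C$, together with the set of infinite points.

Replace each finite point by a set of $m$ vertices and each $\infty_s$ by a set of $w_s$ vertices. These disjoint sets are the fibres, and $V$ is their union. A class is the union of the fibres over a group. The cell of a line is the complete multipartite graph whose parts are the fibres of its $u+1$ points. Let $\Gamma$ be the sum of all cells.
\end{construction}

Every point lies on exactly $q$ lines. Two distinct points lie on exactly one common line if they are in different groups, and on none otherwise. Therefore $\Gamma$ is the complete multipartite graph whose parts are the classes. By Lemma \ref{lempar}, we have $|V|=n-h\leq2muq$, and each cell has at most $2mu$ vertices. Moreover, each fibre makes up at most a fraction $8k^2/q$ of its class.

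Since the cells are edge-disjoint, they can be decomposed independently. The next lemma shows how much can be prescribed in each of them. Put $\sigma=\lfloor u/(4k^2)\rfloor$.

\begin{lemma}\label{lemcell}
Let $B_1,\ldots,B_t$, where $0\leq t\leq\sigma$, be blocks that span cliques in one cell. Suppose that no two of them meet the same finite fibre. Then the cell has a decomposition containing $B_1,\ldots,B_t$.
\end{lemma}

\begin{proof}
Note first that $K_{k^a\times s}$ has a decomposition for all $a\geq0$ and $s\geq M$. This follows by induction from Lemma \ref{lembeth}, because for $a\geq1$ this graph is the sum of $K_{k\times k^{a-1}s}$ and $k$ copies of $K_{k^{a-1}\times s}$.

Let $W$ be the infinite fibre of the cell, and write $w=|W|=k^im$. We have $w\leq4k^2u\leq mu/(4k)$, so $i\leq j$. Arrange the $(k-1)k^j$ finite fibres into bundles of $k^i$ fibres, and arrange the bundles into $k^{j-i}$ families of $k-1$ bundles. The edges inside a bundle form $K_{k^i\times m}$. The edges between different families form $K_{k^{j-i}\times(k-1)w}$. The remaining edges form one copy of $K_{k\times w}$ for each family, whose parts are $W$ and the bundles of that family. Hence the cell has a decomposition $\ml D$.

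Next we choose $B_1',\ldots,B_t'\in\ml D$ in turn, so that $B_a'\cap W=B_a\cap W$ for all $a$ and no two of them meet the same finite fibre. When $B'_a$ is to be chosen, the finite fibres already met contain at most $k\sigma m\leq mu/(4k)$ vertices. Let $z$ be the vertex of $B_a\cap W$ if there is one, and otherwise any vertex of a finite fibre not yet met. At least $(u-1)m/(k-1)>mu/(2k)$ blocks of $\ml D$ contain $z$, and they are disjoint outside $z$. At most $mu/(4k)+w\leq mu/(2k)$ of them contain a vertex other than $z$ that lies in $W$ or in a fibre already met. Any other block through $z$ serves as $B_a'$.

Finally, by permuting the finite fibres and the vertices inside them, we obtain an automorphism of the cell that fixes $W$ pointwise and maps each $B_a'$ to $B_a$. The image of $\ml D$ is the required decomposition.
\end{proof}

In particular, $\Gamma$ has a decomposition.

\subsection{Switches and absorbers}

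For distinct vertices $a,b,c,d$, write
$$[a,b,c,d]=ab-bc+cd-da.$$
We call $bc$ and $da$ the \emph{negative pairs} of the quadruple $(a,b,c,d)$. Note that $-[a,b,c,d]=[b,c,d,a]$.

\begin{lemma}\label{lemswitch}
Given $(a,b,c,d)$, take new distinct vertices $z_{ij}$ for $i,j\in[k-1]$ with $(i,j)\neq(1,1)$. Let $R_i$ be the $i$-th row of the array $(z_{ij})$ with $b$ in position $(1,1)$, and let $C_j$ be its $j$-th column with $d$ in position $(1,1)$. Put
$$\ml S^-=\big\{\{c\}\cup R_i,\ \{a\}\cup C_i\mid i\in[k-1]\big\},\qquad
\ml S^+=\big\{\{a\}\cup R_i,\ \{c\}\cup C_i\mid i\in[k-1]\big\}.$$
Then $\partial\ml S^+-\partial\ml S^-=[a,b,c,d]$.
\end{lemma}

\begin{proof}
Both families cover once every pair inside some $R_i$ or $C_j$, and every pair $az_{ij}$ or $cz_{ij}$. The only other pairs covered are $ab$ and $cd$ by $\ml S^+$, and $bc$ and $da$ by $\ml S^-$.
\end{proof}

\begin{example}
For $k=3$ the family $\ml S^-$ consists of $\{c,b,z_{12}\}$, $\{c,z_{21},z_{22}\}$, $\{a,d,z_{21}\}$ and $\{a,z_{12},z_{22}\}$, and $\ml S^+$ is obtained by exchanging $a$ and $c$. If $b$ and $d$ are identified, this is the classical Pasch switch.
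\end{example}

\begin{construction}\label{conabs}
Let $L$ be a divisible multigraph on $V$, and call the elements of $V$ roots. We define two families of blocks $\ml N$ and $\ml P$ on a larger abstract vertex set.

Step 1. List each root $x$ exactly $\deg_L(x)/(k-1)$ times. The length $2e(L)/(k-1)$ of the list is a multiple of $k$. Cut the list into segments of length $k$, and make each segment the top row of a $k\times k$ array whose other entries are new vertices. The $k-1$ lower rows of each array are called bars and are put into $\ml N$. The $k$ columns are called posts and are put into $\ml P$. Set
$$F^+=L+\partial\{\text{bars}\},\qquad F^-=\partial\{\text{posts}\}.$$
Every vertex has the same degree in $F^+$ and $F^-$, and no pair is an edge of both.

Step 2. At each vertex, match the incident edges of $F^+$ with those of $F^-$. This splits $F^++F^-$ into closed trails $x_0x_1\cdots x_{2l-1}x_0$ with $l\geq2$, where $x_ix_{i+1}$ comes from $F^+$ for even $i$ and from $F^-$ for odd $i$. For each trail take new vertices $y_0,\ldots,y_{2l-1}$, called ring vertices. With indices modulo $2l$, we have
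\begin{equation}\label{ladder}
\sum_{i=0}^{2l-1}(-1)^ix_ix_{i+1}=\sum_{i=0}^{2l-1}(-1)^i[x_i,x_{i+1},y_{i+1},y_i]-\sum_{i=0}^{l-2}(-1)^i[y_i,y_{i+1},y_{2l-2-i},y_{2l-1-i}].
\end{equation}
Rewrite each term $-[a,b,c,d]$ on the right as $[b,c,d,a]$. Let $\ml Q$ be the set of quadruples so obtained from all trails.

Step 3. For each quadruple in $\ml Q$, apply Lemma \ref{lemswitch} with its own new vertices $z_{ij}$. Put $\ml S^-$ into $\ml N$ and $\ml S^+$ into $\ml P$.
\end{construction}

The roots, bar vertices and ring vertices are called \emph{primary}.

\begin{lemma}\label{lemabs}
Suppose that $\Delta(L)\leq\Lambda$. Then Construction \ref{conabs} has the following properties.
\begin{itemize}
\item[(1)] $\partial\ml P=\partial\ml N+L$.
\item[(2)] The negative pairs of the quadruples in $\ml Q$ are all distinct. Each of them lies in a post or contains a ring vertex. Every non-root forms a negative pair with at most one root.
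\item[(3)] A ring vertex lies in at most $4$ quadruples, and a bar meets at most $2k(k-1)$ quadruples.
\item[(4)] Each block of $\ml N$ contains at most one root, each root lies in at most $2k\Lambda$ blocks of $\ml N$, and $|\ml N|\leq3k^2\Lambda|V|$.
\end{itemize}
\end{lemma}

\begin{proof}
We first verify (\ref{ladder}). In the first sum on the right the pairs $x_iy_i$ cancel, leaving $\sum_i(-1)^i(x_ix_{i+1}+y_iy_{i+1})$. In the second sum the pairs $y_iy_{2l-1-i}$ with $1\leq i\leq l-2$ cancel, leaving $\sum_{i=0}^{2l-1}(-1)^iy_iy_{i+1}$. This proves (\ref{ladder}). Summing over the trails, we see that Step 3 contributes $F^+-F^-$ to $\partial\ml P-\partial\ml N$, which gives (1).

The negative pairs arising from one trail are its edges in $F^-$, the pairs $x_iy_i$, the pairs $y_iy_{i+1}$, and the pairs $y_iy_{2l-1-i}$ with $1\leq i\leq l-2$. Each of them is negative in exactly one quadruple. A bar vertex lies in exactly one post, and a post contains exactly one root. This gives (2).

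A vertex of degree $\delta$ in $F^+$ occurs $\delta$ times on the trails, and hence lies in $2\delta$ quadruples. Bar vertices have $\delta=k-1$, and a ring vertex occurs in at most two terms of each sum in (\ref{ladder}). This gives (3).

The primary vertices in a block of $\ml N$ form a bar, a negative pair or a single vertex, so they include at most one root. A root lies in at most $2\Lambda$ quadruples, and in at most $k-1$ blocks of $\ml N$ for each. Finally, there are at most $\Lambda|V|/k$ bars, and $|\ml Q|\leq3e(F^-)\leq3k\Lambda|V|/2$. Each quadruple contributes $2(k-1)$ blocks to $\ml N$, and (4) follows.
\end{proof}

\begin{remark}
Writing a signed graph with zero degrees as a sum of alternating $4$-cycles goes back to the work on integral designs \cite{GJ,Wilson73}. Families satisfying (1) are absorbers in the sense of Barber, K\"uhn, Lo and Osthus \cite{BKLO}, whose transformers suggested Lemma \ref{lemswitch}. The feature needed here is that each $z_{ij}$ lies in only two blocks of $\ml N$. It can therefore be placed at the intersection of two lines.
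\end{remark}

\subsection{Placing the absorber on the lines}

\begin{theorem}\label{thmabs}
Let $L$ be a divisible multigraph on $V$ with $\Delta(L)\leq M^4$ and with no edge inside a fibre. Then $\Gamma+L$ has a decomposition.
\end{theorem}

\begin{proof}
Put $\Lambda=M^4$, and take $\ml N,\ml P,\ml Q$ from Construction \ref{conabs}. We will assign a point $\pi(v)$ to each abstract vertex $v$ and a line $\ell_B$ to each $B\in\ml N$. For a root $x$, the point $\pi(x)$ is the one whose fibre contains $x$. The assignment will satisfy the following conditions.
\begin{itemize}
\item[(A)] The vertices of each $B\in\ml N$ receive $k$ distinct points of $\ell_B$.
\item[(B)] Two different blocks with the same line do not use the same finite point.
\item[(C)] Each line is assigned to at most $\sigma$ blocks.
\end{itemize}

Let us first see that this is enough. Let $\varphi$ fix the roots and send every other vertex $v$ to any vertex in the fibre of $\pi(v)$. By (A) and (B), the sets $\varphi(B)$ with $B\in\ml N$ are distinct blocks. Applying Lemma \ref{lemcell} to every cell, we obtain a decomposition $\ml D$ of $\Gamma$ that contains all of them. By Lemma \ref{lemabs}(1), every pair inside a block of $\ml P$ is an edge of $L$ or lies in a block of $\ml N$. So $\varphi$ is also injective on each block of $\ml P$, and $\partial\varphi(\ml P)=\partial\varphi(\ml N)+L$. Replacing $\varphi(\ml N)$ by $\varphi(\ml P)$ in $\ml D$ gives a decomposition of $\Gamma+L$.

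\medskip
{\bf Step 1: The random assignment.}

Call the bars and the quadruples \emph{units}. Each block of $\ml N$ belongs to one unit. For every point, fix a numbering of the $q$ lines through it. All the following choices are uniform and independent.
\begin{itemize}
\item For each bar $B$, choose a line $\ell_B$. For each $v\in B$, choose one of the $u$ finite points of $\ell_B$ as $\pi(v)$.
\item For each ring vertex $y$, choose a finite point $\pi(y)$.
\item For each quadruple $(a,b,c,d)$, choose $2(k-2)$ numbers in $[q]$. They specify lines $\alpha_2,\ldots,\alpha_{k-1}$ through $\pi(c)$ and lines $\beta_2,\ldots,\beta_{k-1}$ through $\pi(a)$.
\item For each block of $\ml N$, choose a label in $[\sigma]$.
\end{itemize}
For a quadruple, let $\alpha_1$ be the line through $\pi(b)$ and $\pi(c)$, and let $\beta_1$ be the line through $\pi(d)$ and $\pi(a)$. Each is defined only if its two points are in different groups. We assign $\alpha_i$ to the block $\{c\}\cup R_i$ and $\beta_j$ to the block $\{a\}\cup C_j$.

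The point of each primary non-root is uniform on the $uq$ finite points, so it lies on a given line with probability $1/q$. We record two further facts.

\emph{Fact 1. Each negative pair of a quadruple has an end whose point is uniform on the finite points and independent of the points of the other three vertices.} If the pair contains a ring vertex, take that vertex. Otherwise the pair lies in a post and the other two vertices are ring vertices. Since a post meets each bar at most once, any non-root end will do.

\emph{Fact 2. Let $v_1,v_2,v_3$ be distinct primary vertices, not all in one bar. Suppose that at most one is a root, or that exactly two are roots and these are adjacent in $L$. Then their points lie on a common line with probability at most $2/u$.} Any two of the three points coincide with probability at most $1/u$. For two roots this holds because $L$ has no edge inside a fibre. Suppose first that some non-root, say $v_3$, shares a bar with neither of the others. If $\pi(v_1)\neq\pi(v_2)$, then at most one line contains both, and it contains $\pi(v_3)$ with probability $1/q$. In the remaining case, two of the vertices lie in a bar $B$ and the third is a root $x$. If the first two points are distinct, the common line must be $\ell_B$, which contains $\pi(x)$ with probability $1/q$.

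\medskip
{\bf Step 2: Valid units.}

A bar is \emph{valid} if its $k$ points are distinct. This fails with probability at most $k^2/u$. A quadruple is \emph{valid} if the following hold.
\begin{itemize}
\item[(V1)] The lines $\alpha_1$ and $\beta_1$ are defined.
\item[(V2)] The lines $\alpha_i$ are distinct and miss $\pi(a)$. The lines $\beta_j$ are distinct and miss $\pi(c)$.
\item[(V3)] For $(i,j)\neq(1,1)$, the lines $\alpha_i$ and $\beta_j$ meet in a finite point. This point differs from $\pi(b)$ if $j\geq2$, and from $\pi(d)$ if $j=1$.
\end{itemize}
For a valid quadruple, let $\pi(z_{ij})$ be the point in (V3). Its $2(k-1)$ lines are distinct, two lines $\alpha_i$ meet only in $\pi(c)$, and two lines $\beta_j$ meet only in $\pi(a)$. It follows that (A) holds for all its blocks.

By Fact 1, (V1) fails with probability at most $2/u$. By Fact 2, each of the events $\pi(a)\in\alpha_1$ and $\pi(c)\in\beta_1$ has probability at most $2/u$. If none of these happens, then $\pi(a)\neq\pi(c)$, and each of the other $2(k-2)$ lines violates (V2) with probability at most $k/q$.

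For (V3) with $j\geq2$, fix the primary points and a line $\alpha_i$ that misses $\pi(a)$. At least $u-2$ finite points of $\alpha_i$ differ from $\pi(b)$ and lie outside the group of $\pi(a)$. They are joined to $\pi(a)$ by distinct lines. Hence $\beta_j$ violates (V3) for this $i$ with probability at most $(q-u+2)/q\leq2u^{-2/5}$. The case $j=1$, $i\geq2$ is symmetric. So every unit is invalid with probability at most
\begin{equation}\label{invalid}
6/u+2k^2/q+2k^2u^{-2/5}\leq3k^2u^{-2/5}.
\end{equation}

\medskip
{\bf Step 3: Two blocks rarely have the same line.}

We claim that for distinct $B,B'\in\ml N$,
\begin{equation}\label{sameline}
\Pr(\ell_B\text{ and }\ell_{B'}\text{ are defined and equal})\leq2/u.
\end{equation}
If one of the lines is $\alpha_i$ or $\beta_i$ with $i\geq2$, we expose its number last and get the bound $1/q$. If both blocks are bars, the probability is $1/q^2$. If $B$ is a bar and $\ell_{B'}$ is the line of a negative pair, then one end of that pair lies outside $B$. Its point is independent of $\ell_B$ and lies on $\ell_B$ with probability $1/q$.

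It remains to consider the lines of two negative pairs. By Lemma \ref{lemabs}(2), their union has at least three vertices, at least two of which are non-roots. If the union contains a root, apply Fact 2 to it and two non-roots. Otherwise apply Fact 2 to one of the pairs and a third vertex of the union, noting that no negative pair lies in a bar. This proves (\ref{sameline}).

\medskip
{\bf Step 4: Expected loads.}

For $B\in\ml N$ and a line $\ell$, put
$$\theta(B,\ell)=\left\{\begin{array}{ll}
1/q^2&\text{if $B$ contains no root},\\[1mm]
1/q&\text{if $B$ contains a root $x$ and $\pi(x)\in\ell$},\\[1mm]
0&\text{otherwise}.\end{array}\right.$$
The primary vertices of $B$ form a bar, a negative pair or a single vertex. In each case the definition of $\ell_B$, together with Fact 1 for a negative pair, gives $\Pr(\ell_B=\ell)\leq\theta(B,\ell)$. We claim that for every non-root $v\in B$ and every finite point $p\in\ell$,
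\begin{equation}\label{flag}
\Pr(\text{the unit of $B$ is valid},\ \ell_B=\ell,\ \pi(v)=p)\leq\theta(B,\ell)/u.
\end{equation}
If $v$ is primary, this follows from the same computation, with $\pi(v)$ restricted to one of the $u$ finite points of $\ell$. Otherwise we may assume by symmetry that $B=\{c\}\cup R_i$ and $v=z_{ij}$. The event in (\ref{flag}) then requires $\alpha_i=\ell$, $p\in\beta_j$ and $p\neq\pi(a)$. If $j\geq2$, exposing the number of $\beta_j$ last gives a further factor of at most $1/q$. If $j=1$, the event also requires $p\neq\pi(d)$. Condition on the number of $\alpha_i$ and on the points of the three vertices other than the end of $da$ given by Fact 1. This determines $\alpha_i$. The remaining point has to lie on the line joining $p$ to the point of the other end of $da$, which again has probability at most $1/q$. This proves (\ref{flag}).

Since $|V|\leq2muq$ and a cell has at most $2mu$ vertices, Lemma \ref{lemabs}(4) gives
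\begin{equation}\label{lineload}
\sum_{B\in\ml N}\theta(B,\ell)\leq\frac{6k^2\Lambda muq}{q^2}+\frac{2mu\cdot2k\Lambda}{q}\leq10k^2\Lambda m.
\end{equation}

A block $B$ of a valid unit \emph{claims} the pair $(\ell_B,p)$ for each finite point $p$ that it uses, and also the pair formed by $\ell_B$ and its label. Thus a unit claims at most $2(k-1)(k+1)<2k^2$ pairs. By (\ref{flag}) and (\ref{lineload}), the expected number of blocks claiming a given pair $(\ell,p)$ is at most
$$10k^2\Lambda m/u+2k\Lambda m/q,$$
where the second term accounts for the $m$ roots in the fibre of $p$. For a pair formed by a line and a label, the expected number is at most $10k^2\Lambda m/\sigma$. Both quantities are at most $50k^4\Lambda m/u$.

\medskip
{\bf Step 5: The local lemma.}

Regard all choices made for one bar, for one ring vertex or for one quadruple, including labels, as one random variable. A unit depends on at most five variables. By Lemma \ref{lemabs}(3), a variable affects at most $2k^2$ units. Call two distinct units \emph{neighbours} if they depend on a common variable. Then a unit has at most $10k^2$ neighbours. The bad events are that
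\begin{itemize}
\item a given unit is invalid;
\item two given neighbours have a common line;
\item two given distinct units, which are not neighbours, are valid and claim a common pair.
\end{itemize}
Each bad event depends on at most ten variables.

Fix a unit $U$. Every other unit that is not a neighbour of $U$ is independent of $U$. So by Step 4, the events of the third kind involving $U$ have total probability at most $2k^2\cdot50k^4\Lambda m/u$. A unit has fewer than $2k$ blocks, so by (\ref{sameline}) the events of the second kind involving $U$ have total probability at most $10k^2\cdot4k^2\cdot2/u$. Together with (\ref{invalid}), this shows that the probabilities of the bad events depending on any one variable sum to at most
$$2k^2\Big(3k^2u^{-2/5}+\frac{80k^4}{u}+\frac{100k^6\Lambda m}{u}\Big)\leq\frac{6k^4}{M^2}+\frac{160k^6}{M^5}+\frac{800k^{11}}{M}\leq\frac1{40}.$$
Here we used $u\geq M^6/(2k)\geq M^5$, $\Lambda m\leq2k^2M^5$ and $k^{15}\leq M$.

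By Lemma \ref{lemlll}, some outcome avoids all bad events. In this outcome all units are valid, so (A) holds. Two blocks with the same line belong to distinct units that are not neighbours, so they claim no common pair. Hence they share no finite point and have different labels, which gives (B) and (C).
\end{proof}

\section{Optimal constructions for designs and constant weight codes}\label{secopt}

The graph $\Gamma$ misses the pairs inside its classes and the pairs that meet the $h$ vertices outside $V$. In this section we cover almost all pairs of the first kind and all pairs of the second kind, and absorb the rest by Theorem \ref{thmabs}.

\begin{lemma}\label{lemleave}
Let $s\geq gM^3$ be a multiple of $g$. Then $K_s$ has a packing whose leave has maximum degree at most $kgM^3+gk^2\log_2s$. Moreover, the vertex set can be partitioned into cliques of this leave whose orders are multiples of $g$ and are at least $gM^3$.
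\end{lemma}

\begin{proof}
We use induction on $s$. If $s<kgM^3$, take the empty packing. Otherwise split the vertices into $k$ parts whose sizes are multiples of $g$ and differ by at most $g$. All these sizes lie between $gM^3$ and $s/2$. Add fewer than $gk$ dummy vertices to make the parts equal, apply Lemma \ref{lembeth}, and discard all blocks that contain a dummy vertex. Each real vertex lies in fewer than $gk$ discarded blocks, so fewer than $gk^2$ of its edges to other parts remain uncovered. Now apply the induction hypothesis inside each part.
\end{proof}

\begin{construction}\label{conmain}
Let $X$ be a set of $h$ vertices disjoint from $V$, so that $|V\cup X|=n$. The size $s$ of each class is a multiple of $g$ and is at least $gM^3$. Pack the complete graph on each class by Lemma \ref{lemleave}. The leave has maximum degree at most $3k^2M^3$, and each fibre in the class has at most $8k^2s/q$ vertices. Since $48k^4M^3<q$, Lemma \ref{lemss} allows us to permute the class so that no edge of the leave lies inside a fibre.

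Let $\ml B_0$ be the union of these packings and $L_0$ the union of their leaves. Then the complete graph on $V$ equals $\Gamma+\partial\ml B_0+L_0$. Let $Y_1,\ldots,Y_t$ be the resulting partition of $V$ into cliques of $L_0$. Put $A_1=Y_1\cup X$, and $A_i=Y_i$ for $i\geq2$.
\end{construction}

Each $A_i$ has at least $M^3$ vertices, and $|A_i|$ is even for $i\geq2$.

\begin{theorem}\label{thmmain}
Let $1\leq\lambda\leq k(k-1)$. Let $D$ be a simple graph on $V\cup X$ with $\Delta(D)\leq M$, each of whose edges lies inside some $A_i$. If $G=\lambda K_n-D$ is divisible, then $G$ has a decomposition.
\end{theorem}

\begin{proof}
We first construct a packing $\ml B_1$ of $G$ that covers every edge meeting $X$, and otherwise uses only edges inside the sets $Y_i$. Recall that $h\leq2k^3M$ and $\lambda<k^2$.

Extend each edge of $G$ inside $X$, counted with multiplicity, to a block by adding $k-2$ vertices of $Y_1$. We require that no added vertex is used twice, and that none is adjacent in $D$ to a vertex of $X$ or to another vertex of its block. A greedy choice succeeds, since at each step the number of forbidden vertices is at most
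$$\lambda kh^2+hM+kM\leq M^3<|Y_1|.$$

Now treat the pairs $(x,i)\in X\times[t]$ one after another. Let $E$ be the set of uncovered edges of $G$ between $x$ and $Y_i$, with parallel edges regarded as distinct. For $i\geq2$ we have $|E|=\lambda|Y_i|$, which is a multiple of $k-1$. Since $k-1$ divides $\deg_G(x)$ and all edges inside $X$ are covered, $|E|$ is also a multiple of $k-1$ for $i=1$. In both cases $|E|\geq|Y_i|-M^3\geq(k-1)M^3$.

Join two members of $E$ if their ends in $Y_i$ are equal, are adjacent in $D$, or lie together in a block of $\ml B_1$ chosen earlier. A vertex of $Y_i$ lies in at most $\lambda h$ earlier blocks, because each of them uses one of its edges to $X$. So this auxiliary graph has maximum degree at most
$$\lambda(1+M+\lambda hk)\leq M^2<|E|/(k-1).$$
By Lemma \ref{lemhs}, $E$ splits into independent sets of size $k-1$. Each of them spans a block containing $x$, and we add these blocks to $\ml B_1$. A pair inside $Y_i$ that they cover is not in $D$ and was not covered earlier. It is covered at most $\lambda$ times, since each of its ends lies in at most $\lambda$ of the new blocks. Thus $\ml B_1$ remains a packing of $G$, and in the end it covers every edge that meets $X$.

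The edges of $D$ and of $\partial\ml B_1$ inside $V$ all lie in the cliques $Y_i$ of $L_0$. Therefore
$$L=G-\lambda\Gamma-\lambda\,\partial\ml B_0-\partial\ml B_1$$
is a submultigraph of $\lambda L_0$. It has no edge inside a fibre, and $\Delta(L)\leq3k^4M^3\leq M^4$. It is divisible, because $G$ is divisible and $\Gamma$ has a decomposition. By Theorem \ref{thmabs}, $\Gamma+L$ has a decomposition. Adding $\lambda-1$ decompositions of $\Gamma$, $\lambda$ copies of $\ml B_0$ and one copy of $\ml B_1$ gives a decomposition of $G$.
\end{proof}

\subsection{Steiner systems and block designs}

\begin{theorem}\label{thmdesign}
There is an absolute constant $n_0$ with the following property. For all $k\geq3$, $\lambda\geq1$ and $n\geq\max\{n_0,k^{200}\}$, a $2$-$(n,k,\lambda)$ design exists if and only if (\ref{admissible}) holds. In particular, $v(k)\leq k^{200}$ for all sufficiently large $k$.
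\end{theorem}

\begin{proof}
Only sufficiency needs proof. Write $\lambda=\lambda_0+ak(k-1)$ with $1\leq\lambda_0\leq k(k-1)$ and $a\geq0$. The conditions (\ref{admissible}) hold for the indices $\lambda_0$ and $k(k-1)$. Theorem \ref{thmmain} with $D$ empty gives a design of each index. Take one copy of the first and $a$ copies of the second.
\end{proof}

\begin{corollary}\label{corembed}
Let $k\geq3$, and let $\ml B$ be a packing of $K_v$. If $n\geq\max\{n_0,k^{200},v^{13}\}$ satisfies (\ref{admissible}) with $\lambda=1$, then some $S(2,k,n)$ contains $\ml B$.
\end{corollary}

\begin{proof}
We have $v\leq M$. Place $\ml B$ inside $A_1$ and apply Theorem \ref{thmmain} with $\lambda=1$ and $D=\partial\ml B$.
\end{proof}

\begin{remark}
Finite embeddings were first obtained by Ganter \cite{Ganter}. For fixed $k$ and sufficiently large $v$, embeddings of order linear in $v$ are known \cite{NSW}. The new feature of Corollary \ref{corembed} is that the bound is polynomial in $k$ and $v$ simultaneously.
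\end{remark}

\subsection{Optimal constant weight codes}

\begin{theorem}\label{thmcode}
Let $k\geq3$ and $n\geq\max\{n_0,k^{200}\}$. Then
$$A(n,2k-2,k)=\left\{\begin{array}{ll}
J(n,k)-1&\text{if }(k-1)\mid(n-1)\text{ and }k(k-1)\nmid n(n-1),\\[1mm]
J(n,k)&\text{otherwise}.\end{array}\right.$$
\end{theorem}

\begin{proof}
Write $n-1=(k-1)r+\rho$ with $0\leq\rho<k-1$, and $nr=kJ(n,k)+\tau$ with $0\leq\tau<k$. A packing of $K_n$ with $J(n,k)$ blocks would have a leave with degree sum
\begin{equation}\label{degsum}
n(n-1)-k(k-1)J(n,k)=n\rho+(k-1)\tau,
\end{equation}
and this number is even.

{\bf Case 1: $\rho>0$}.

Prescribe the degree $\rho+k-1$ for $\tau$ vertices of $A_1$, and the degree $\rho$ for all other vertices. The prescribed degrees have an even sum on $A_i$ for $i\geq2$, and hence also on $A_1$ by (\ref{degsum}). A sequence of $s\geq M^3$ integers from $[2k]$ with even sum is the degree sequence of a simple graph. This follows from the Erd\H{o}s--Gallai criterion \cite{EG}, since any $a$ terms sum to at most $2ka\leq a(a-1)+(s-a)$. Choose such a graph on each $A_i$, and let $D$ be their union. Then $K_n-D$ is divisible and has $\binom k2J(n,k)$ edges. Theorem \ref{thmmain} gives a packing that attains the bound (\ref{johnson}).

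{\bf Case 2: $\rho=0$}.

Here $\tau=0$ if and only if $k(k-1)\mid n(n-1)$, and in that case Theorem \ref{thmdesign} applies. Suppose that $\tau>0$. All degrees in the leave of a packing are multiples of $k-1$, so a nonempty leave has degree sum at least $k(k-1)$. This exceeds (\ref{degsum}), so no packing has $J(n,k)$ blocks. On the other hand, $(k-1)(k+\tau)$ is even, so there is a $(k-1)$-regular simple graph $D$ on $k+\tau$ vertices of $A_1$. Then $K_n-D$ is divisible, and Theorem \ref{thmmain} gives a packing with $J(n,k)-1$ blocks.
\end{proof}

\begin{remark}
The formula, and the approach of choosing the leave first, are due to Caro and Yuster \cite{CY}, who treated fixed $k$ and sufficiently large $n$. Theorem \ref{thmcode} shows that the formula remains valid when the weight grows like a fixed power of the length.
\end{remark}

\section{Discussions and concluding remarks}\label{secend}

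We have shown that Wilson's theorem holds above a threshold that is polynomial in the block size, and we have determined $A(n,2k-2,k)$ in the same range. Together with the Bruck--Ryser theorem, this gives
$$2\leq\limsup_{k\to\infty}\frac{\log v(k)}{\log k}\leq200.$$
We have not determined this limit, and we have not tried to optimize the upper bound. The largest loss comes from the exponent in Lemma \ref{lembeth}. An exponent close to $2$ would need a new idea, since our inner structures are built from transversal designs whose orders are divisible by $k$.

The bound is polynomial because a switch imposes no algebraic condition on the positions of its vertices. Each $z_{ij}$ only has to lie on two lines, and all but a polynomially small fraction of the pairs of lines in Construction \ref{conhost} meet. It is natural to ask whether Steiner systems $S(t,k,n)$ of fixed strength $t\geq3$ also exist above a threshold polynomial in $k$, and whether the same holds for resolvable designs. Our argument does not answer these questions.

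\end{document}
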